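\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{de}{Definition}[section]
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{Finsler Metrics of Constant Determinant Curvature on Complex Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a uniformization theorem for complex Finsler metrics in complex dimension two. Every compact complex surface which admits a Finsler metric of negative Kobayashi curvature, that is, every surface with ample cotangent bundle, carries exactly one Finsler metric of determinant curvature one. No stability hypothesis is needed. The metric minimizes a normalized Busemann volume, and it is Hermitian only on ball quotients.
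\end{abstract}

\section{Introduction}

A compact Riemann surface with a negatively curved metric has a unique conformal metric of curvature $-1$. The theorem of Aubin and Yau extends this to K\"ahler metrics of negative Ricci curvature. For negativity of the whole tangent bundle, the natural setting is Finsler geometry. By Kobayashi \cite{Ko}, a vector bundle is ample if and only if its dual has a complex Finsler metric of negative curvature, and the corresponding statement for Hermitian metrics is false \cite{DX}. One would like to single out a canonical metric among the negatively curved Finsler metrics of a manifold.

B. Chen, Y. Shen and L. Zhao \cite{CSZ} looked for canonical complex Finsler metrics in a conformal class. They studied K\"ahler Finsler metrics, an Einstein condition, and a Yamabe type problem for a curvature averaged over the fibres. The K\"ahler condition has since proved to be very rigid. X. Ge and X. Zhou \cite{GeZ}, and J. Li and C. Qiu \cite{LQ}, showed that K\"ahler Finsler metrics are Berwald. Such a metric is Hermitian as soon as its Kobayashi curvature is negative \cite{LQ}. Thus new canonical metrics of negative curvature must be sought outside the K\"ahler class.

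The first aim of this paper is to construct such metrics on surfaces. The holomorphic Ricci curvature of \cite{CSZ} is the trace of the Kobayashi curvature $K_{i\bar j}/G$. We use the determinant instead, and put
\be \cD(z,v)=\frac{\det(K_{i\bar j}/G)\,\det(G_{i\bar j})}{\beta^2},\ee
where $\beta(z)$ is the density of the Busemann volume. We call $\cD$ the \textit{determinant curvature}. On a curve it is the Gauss curvature, up to normalization. On a surface its integral is a Chern number (Lemma 2.1).

\begin{thm} For a compact complex surface $M$, the following are equivalent.

\noindent $(i)$ $M$ admits a complex Finsler metric with $\cD>0$.

\noindent $(ii)$ $M$ admits a complex Finsler metric with $\cD=1$.

\noindent $(iii)$ $M=\mathbb{CP}^2$, or the cotangent bundle of $M$ is ample.

\noindent If the cotangent bundle is ample, the metric with $\cD=1$ is unique. It has negative Kobayashi curvature, and its Busemann volume is $\frac{\pi^2}{6}(c_1^2-c_2)$.
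\end{thm}

Here the curvature is constant at every point and in every direction. We denote the unique metric by $G_M$ and call it the \textit{canonical Finsler metric}. By uniqueness, it is preserved by biholomorphisms and by finite unramified coverings. It is also characterized by a sharp volume inequality (Theorem 6.2).

The second aim is to decide when $G_M$ belongs to Hermitian geometry.

\begin{thm} Let $M$ be a compact complex surface with ample cotangent bundle. Then $G_M$ is Hermitian if and only if it is a K\"ahler Finsler metric, and this happens if and only if $M$ is a quotient of the ball.
\end{thm}

So $G_M$ is non-Hermitian whenever $c_1^2<3c_2$. This applies, for instance, to general complete intersection surfaces of high multidegree in $\mathbb{CP}^N$, $N\geq4$, whose cotangent bundles are ample \cite{BD}. See \cite{De} for other examples. To our knowledge, Theorem 1.1 is the first general existence and uniqueness theorem for non-Hermitian Finsler metrics with a constant curvature scalar on compact complex manifolds.

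The equation $\cD=1$ is a Monge-Amp\`ere equation on the projectivized tangent bundle $X$. Along the fibres it has the sign of the K\"ahler Einstein equation on a Fano manifold, so the maximum principle gives no uniform estimate, and one expects an algebraic obstruction. The main point of the paper is that this obstruction always vanishes. Let $L=\mathcal O_X(1)$ and $V=L^3$. The \textit{expected vanishing order} of a prime divisor $D\subset X$ is
\be S(D)=\frac1V\int_0^\infty\vol(L-tD)\,dt.\ee
We call $D$ \textit{horizontal} if it dominates $M$. Such divisors are the foliations and the irreducible webs of $M$.

\begin{thm} Let $M$ be a compact complex surface with ample cotangent bundle. Every horizontal prime divisor $D\subset X$ satisfies
$$S(D)\leq\max\Big\{\frac38,\ \frac12-\frac1{4V}\Big\}<\frac12.$$
\end{thm}

The value $\frac12$ is the one needed in the analysis, and it is reached by products of curves, whose cotangent bundles are only nef. The proof uses Bogomolov's lemma \cite{Bo}, which is special to cotangent bundles. We do not know whether Theorem 1.1 extends to higher dimensions.

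The analytic methods are borrowed from K\"ahler geometry. Our functional is a fibred variant of Ding's functional, and its convexity comes from Berndtsson \cite{Be1,Be2}. We minimize it by the variational method of \cite{BBGZ,BBEGZ}. The passage from expected vanishing orders \cite{BJ} to coercivity adapts K. Zhang's quantization argument \cite{Zh}. The closest earlier equations are the Monge-Amp\`ere type equations of Demailly \cite{Dem} and Pingali \cite{Pi} for Hermitian metrics on bundles, the homogeneous equation of Darvas and Wu \cite{DW} for Finsler metrics, and Kobayashi's Finsler-Einstein equation over a fixed K\"ahler base, studied in \cite{FLW1}.

The paper is organized as follows. In \S2 we write the equation on $X$. Theorem 1.3 is proved in \S3. In \S4 we introduce the volume functional and prove that it is coercive. Existence is obtained in \S5, and uniqueness in \S6, where the proof of Theorem 1.1 is completed. Theorem 1.2 is proved in \S7.

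\section{The determinant curvature}

Let $M$ be a compact connected complex surface, with holomorphic tangent bundle $T'M$ and cotangent bundle $\Omega$. As in \cite{CSZ}, a \textit{complex Finsler metric} is a function $G(z,v)$ on $T'M$ which is smooth and positive for $v\neq0$, satisfies $G(z,\lambda v)=|\lambda|^2G(z,v)$, and has positive definite Levi matrix $G_{i\bar j}=\dot\partial_i\dot\partial_{\bar j}G$. Here $\dot\partial_i=\partial/\partial v^i$ and $\partial_i=\partial/\partial z^i$. Its \textit{Kobayashi curvature} is the Hermitian form $K_{i\bar j}/G$, where
\be K_{i\bar j}=-\partial_i\partial_{\bar j}G+G^{k\bar m}(\partial_i\dot\partial_{\bar m}G)(\partial_{\bar j}\dot\partial_kG).\ee
Write $d\lambda$ for Lebesgue measure in holomorphic coordinates. The \textit{Busemann volume form} is $d\mu=\beta\,d\lambda(z)$, with
\be \beta(z)=\frac{\lambda\{|v|\leq1\}}{\lambda\{G(z,v)\leq1\}}=\pi^2\Big(\int_{T'_zM}e^{-G(z,v)}d\lambda(v)\Big)^{-1}.\ee
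We put $\Vol(G)=\int_Md\mu$. For a Hermitian metric, $\beta=\det(G_{i\bar j})$.

\begin{de} The determinant curvature of $G$ is the function $\cD$ given by $(1.1)$.
\end{de}

The two determinants in (1.1) transform in the same way as $\beta$, so $\cD$ does not depend on the coordinates. Replacing $G$ by $cG$ multiplies $\cD$ by $c^{-2}$. A K\"ahler metric of nonzero constant holomorphic curvature has
$$K_{i\bar j}/G=\kappa\big(G_{i\bar j}+\dot\partial_iG\,\dot\partial_{\bar j}G/G\big),\qquad \kappa\neq0,$$
and hence $\cD=2\kappa^2$.

Let $p:X\to M$ be the bundle of lines in $T'M$, with fibres $X_z\cong\mathbb{CP}^1$. Let $L$ be the dual of the tautological line bundle. Then $p_*L^k=\mathrm{Sym}^k\Omega$ and $V=L^3=c_1^2-c_2$. By definition, $\Omega$ is ample when $L$ is ample.

A Finsler metric induces a Hermitian metric on $L$. In the chart $v=(1,w)$ its weight is $\varphi=\log G(z,1,w)$, and its Chern form is $\omega=dd^c\varphi$, where $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. The form $\omega$ is positive on the fibres. On their $\omega$-orthogonal complement, the horizontal distribution, the complex Hessian of $\varphi$ is $-K_{i\bar j}/G$ (see \cite{Ko} or \cite[\S3]{CSZ}). Hence $\omega$ is a K\"ahler form if and only if the Kobayashi curvature is negative.

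Integrating in (2.2) along each line gives $\beta^{-1}=\pi^{-1}\int_{\mathbb C}e^{-2\varphi}d\lambda(w)$. Therefore
\be d\nu_z=\pi^{-1}\beta e^{-2\varphi}d\lambda(w)\ee
is a probability measure on $X_z$. We define a volume form on $X$ by
\be dm=\frac{6}{\pi^2}\,d\nu_z\,d\mu(z).\ee

\begin{lem} Every complex Finsler metric satisfies $\omega^3=\cD\,dm$. In particular, $\int_X\cD\,dm=c_1^2-c_2$.
\end{lem}
\noindent\textit{Proof}. In the coordinates $v=(t,tw)$ we have $G=|t|^2e^\varphi$. Computing the Levi determinant in these coordinates gives $\varphi_{w\bar w}=e^{-2\varphi}\det(G_{i\bar j})$. The determinant of the complex Hessian of $\varphi$ is the product of its vertical and horizontal parts, so it equals
$$e^{-2\varphi}\det(G_{i\bar j})\det(K_{i\bar j}/G)=\cD\beta^2e^{-2\varphi}.$$
Multiplying by $3!\,\pi^{-3}d\lambda(z)d\lambda(w)$ gives the formula.\hfill$\Box$\\

From now on $\Omega$ is assumed to be ample, except in the proof of Theorem 1.1. Fix a Finsler metric $G_0$ whose Chern form $\omega_0$ is K\"ahler, and denote its measures by $\mu_0,\nu^0_z,m_0$. The Finsler metrics of negative Kobayashi curvature are exactly the metrics $G=e^uG_0$ with
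$$u\in\mathcal H=\{u\in C^\infty(X,\mathbb R)\,|\,\omega_u:=\omega_0+dd^cu>0\}.$$
Unlike a conformal factor, $u$ depends on the direction. Put
\be b_u(z)=-\log\int_{X_z}e^{-2u}d\nu^0_z.\ee
Then $\beta=e^{b_u}\beta_0$ and $d\nu_z=e^{b_u-2u}d\nu_z^0$. By Lemma 2.1, the equation $\cD=1$ becomes
\be \omega_u^3=e^{2b_u-2u}dm_0.\ee

\section{Vanishing along foliations and webs}

For a divisor class $B$ on an $r$-dimensional projective manifold, $\vol(B)$ is its volume, that is, $\limsup r!\,h^0(jB)/j^r$ for integral $B$. It extends continuously to real classes. It does not decrease when an effective divisor is added, and it is positive exactly for big classes. Bigness is preserved and reflected by pull-back under generically finite surjective maps (see \cite[\S2.2]{La}).

We need Bogomolov's lemma \cite{Bo}: \textit{if a line bundle $A$ on a projective surface admits a nonzero map $A\to\Omega$, then $A$ is not big}. We combine it with a standard restriction estimate.

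\begin{lem} Let $Y$ be a projective manifold of dimension $r\geq2$. Let $L$ be a line bundle with $qL$ very ample, and let $H\in|qL|$ be smooth. For every real class $B$ and every $a\geq0$,
\be \vol_Y(B+aL)\leq\vol_Y(B)+\frac rq\int_0^a\vol_H\big((B+yL)|_H\big)\,dy.\ee
\end{lem}
\noindent\textit{Proof}. Let $B$ and $\epsilon>0$ be rational, and let $j$ be sufficiently divisible. The restriction sequences, and the effectivity of $H|_H$, give
\begin{align*}
h^0(Y,jB+j\epsilon H)-h^0(Y,jB)&\leq\sum_{i=1}^{j\epsilon}h^0(H,jB+iH)\\
&\leq j\epsilon\,h^0(H,jB+j\epsilon H).
\end{align*}
Hence $\vol_Y(B+\epsilon H)-\vol_Y(B)\leq r\epsilon\,\vol_H(B+\epsilon H)$. Sum these inequalities over a subdivision of $[0,a/q]$, let its mesh tend to zero, and use the continuity of the volume.\hfill$\Box$\\

\noindent\textit{Proof of Theorem 1.3}. A horizontal prime divisor has class $kL-p^*A$, where $k\geq1$ and $A$ is a line bundle on $M$. Put $\xi=\frac1kp^*A=L-\frac1kD$. For $t>1/k$ the class $L-tD$ is negative on the fibres, so its volume is zero. Hence
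\be S(D)=\frac1{kV}\int_0^1\vol_X\big(s\xi+(1-s)L\big)\,ds.\ee
Choose $q$ with $qL$ very ample, and a smooth surface $H\in|qL|$ different from $D$. Since $\xi$ is pulled back from a surface, $\vol_X(\xi)=0$. Lemma 3.1 gives
\be \vol_X\big(s\xi+(1-s)L\big)\leq\frac3q\int_0^{1-s}\vol_H(s\xi+yL)\,dy.\ee

Suppose first that $k\geq2$. As $D|_H$ is effective,
$$\vol_H(s\xi+yL)\leq\vol_H\big((s+y)L\big)=q(s+y)^2V.$$
So (3.3) is at most $(1-s^3)V$, and $S(D)\leq\frac3{4k}\leq\frac38$.

Now let $k=1$. The section defining $D$ is a nonzero element of
$$H^0(X,L-p^*A)=\mathrm{Hom}(A,\Omega).$$
By Bogomolov's lemma, $A$ is not big. The map $H\to M$ is surjective and generically finite, so $\vol_H(\xi)=0$. We can therefore cut once more, by a smooth curve $C\in|qL|_H|$. Since $L$ is ample, $L^2\cdot D$ is a positive integer, and $\xi\cdot L^2=V-L^2\cdot D\leq V-1$. For $s,x\geq0$ it follows that
$$\vol_C(s\xi+xL)=\max\{\deg_C(s\xi+xL),0\}\leq q^2\big(s(V-1)+xV\big).$$
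Lemma 3.1 on $H$ now gives
$$\vol_H(s\xi+yL)\leq q\big(2sy(V-1)+y^2V\big).$$
Substituting in (3.3), we obtain
\be \vol_X\big(s\xi+(1-s)L\big)\leq3s(1-s)^2(V-1)+(1-s)^3V.\ee
The integral of the right hand side over $[0,1]$ is $\frac14(2V-1)$. By (3.2), $S(D)\leq\frac12-\frac1{4V}$.\hfill$\Box$\\

\noindent\textbf{Remark.} Let $f:M\to\Sigma$ be a smooth fibration whose base and fibres have genus at least two, and suppose that $\Omega$ is nef. Let $D$ be the foliation by the fibres, so that $A=f^*K_\Sigma$. Then the classes in (3.2) are nef, $A^2=0$ and $L^2\cdot p^*A=c_2$. Thus
$$S(D)=\frac12-\frac{c_1^2-2c_2}{4(c_1^2-c_2)}.$$
For a product of curves this equals $\frac12$. So the strict inequality in Theorem 1.3 fails if ampleness is weakened to nefness.\\

The following consequence of Bogomolov's lemma will be used for uniqueness.

\begin{lem} Every holomorphic vector field on $X$ which is tangent to the fibres is zero.
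\end{lem}
\noindent\textit{Proof}. Such fields correspond to traceless holomorphic endomorphisms $\psi$ of $\Omega$. Suppose $\psi\neq0$. Its eigenvalues are constant, so $\psi-c$ has generic rank one for some $c\in\mathbb C$. The double dual of its image is a line bundle $A$ with nonzero maps $\Omega\to A$ and $A\to\Omega$.

Let $B$ be an ample line bundle on $M$. For large $j$, the bundle $\mathrm{Sym}^j\Omega\otimes B^{-1}$ is globally generated, so $A^j\otimes B^{-1}$ has a nonzero section. Thus $A$ is big, which contradicts Bogomolov's lemma.\hfill$\Box$

\section{The volume functional}

The Monge-Amp\`ere energy of $u\in\mathcal H$ is
\be \cE(u)=\frac1{4V}\sum_{j=0}^3\int_Xu\,\omega_u^j\wedge\omega_0^{3-j}.\ee
It extends to $\omega_0$-plurisubharmonic ($\omega_0$-psh) functions by monotonicity. Let $\cE^1$ be the set where it is finite. We use the following facts from pluripotential theory; see \cite{GZ,BBGZ,BBEGZ,Be2}.

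\begin{itemize}
\item[(P1)] $\cE$ is upper semicontinuous in $L^1$ and continuous along decreasing sequences. Every $\omega_0$-psh function is a decreasing limit of elements of $\mathcal H$. For bounded $\omega_0$-psh functions $u,u'$ one has $\cE(u')-\cE(u)\leq V^{-1}\int_X(u'-u)\,\omega_u^3$.
\item[(P2)] There is $\alpha>0$ such that $\int_Xe^{-\alpha u}dm_0$ is uniformly bounded over all $\omega_0$-psh functions with $\sup u=0$. The set $\{\sup u=0,\ \cE(u)\geq-C\}$ is compact in $L^1$, and on it $\int_Xe^{-ru}dm_0$ is bounded for every $r>0$.
\item[(P3)] Let $P(h)$ be the largest $\omega_0$-psh function below $h$. If $u\in\cE^1$ and $f$ is continuous, the derivative of $\cE(P(u+tf))$ at $t=0$ is $V^{-1}\int_Xf\,\omega_u^3$.
\item[(P4)] If $u\in\cE^1$ and $\omega_u^3$ has an $L^r$ density for some $r>1$, then $u$ is continuous.
\item[(P5)] Two bounded $\omega_0$-psh functions are joined by a bounded weak geodesic $u_t$, $0\leq t\leq1$. It is uniformly Lipschitz in $t$, the function $u_{\mathrm{Re}\,\zeta}(x)$ is $\omega_0$-psh in $(\zeta,x)$, and $\cE(u_t)$ is affine in $t$.
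\end{itemize}

Formula (2.5) makes sense for $u\in\cE^1$. We have $b_u\leq2\sup u$, and $b_u$ is finite almost everywhere by (P2). Define
\be \cL(u)=\frac12\log\int_Me^{b_u}d\mu_0=\frac12\log\Vol(e^uG_0),\qquad \cF=\cL-\cE.\ee
The functional $\cL$ is increasing in $u$, and $\cF(u+c)=\cF(u)$ for constants $c$. By monotone convergence and (P1), $\cF$ is continuous along decreasing sequences in $\cE^1$.

\begin{lem} If $u$ is bounded and $\omega_0$-psh, then $b_u+\log\beta_0$ is psh in each coordinate chart. Moreover, $\cL$ is convex along the geodesics of {\rm(P5)}.
\end{lem}
\noindent\textit{Proof}. Berndtsson's theorem \cite{Be1} states that if $\Phi(\zeta,v)$ is psh on $U\times\mathbb C^2$ and invariant under $v\mapsto e^{\sqrt{-1}\theta}v$, then $-\log\int e^{-\Phi}d\lambda(v)$ is psh in $\zeta$. The function $G=e^uG_0$ is psh on $T'M$, because $\log G$ is. Taking $\Phi=G$ and using (2.2) gives the first claim.

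The same theorem, with the parameter of the geodesic as an extra variable, shows that $t\mapsto b_{u_t}(z)$ is convex for each $z$. The convexity of $\cL$ then follows from H\"older's inequality.\hfill$\Box$\\

We now use Theorem 1.3. For a positive integer $k$, put $R_k=H^0(X,kL)$ and $d=\dim R_k$. Sections are measured by the metric induced by $G_0$, and $R_k$ carries the $L^2$ product defined by this metric and $\omega_0^3$.

\begin{lem} There is $\gamma>2$ with the following property. For every sufficiently large and divisible $k$ there are $a,C>0$ such that, for every orthonormal basis $s_1,\dots,s_d$ of $R_k$, the inequality
\be \int_{X_z}\prod_{i=1}^d|s_i|^{-\frac{2\gamma}{kd}}\,d\nu^0_z\leq C\ee
holds for all $z$ in a set of $\mu_0$-measure at least $a$.
\end{lem}
\noindent\textit{Proof}. By Theorem 1.3 we can choose $\gamma>2$ and $\epsilon>0$ with $\gamma(1+\epsilon)S(D)<1$ for all horizontal $D$. By Blum and Jonsson \cite[Corollary 3.6]{BJ}, for all large and divisible $k$, every basis of $R_k$ and every prime divisor $D$ satisfy
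$$\frac1{kd}\sum_i\mathrm{ord}_D(s_i)\leq(1+\epsilon)S(D).$$
So $s=s_1\cdots s_d$ vanishes to order less than $kd/\gamma$ along each horizontal prime divisor. For a general point $z_0$, the restriction $s|_{X_{z_0}}$ is therefore a nonzero binary form whose roots all have multiplicity less than $kd/\gamma$.

Consider a root of multiplicity $l$ and a small coordinate disc $\Delta$ around it. For $z$ near $z_0$, and for all nearby bases, there are exactly $l$ roots $w_1,\dots,w_l$ in $\Delta$. By H\"older's inequality,
$$\int_\Delta\prod_{j=1}^l|w-w_j|^{-\frac{2\gamma}{kd}}d\lambda\leq\prod_{j=1}^l\Big(\int_\Delta|w-w_j|^{-\frac{2l\gamma}{kd}}d\lambda\Big)^{1/l}.$$
This is uniformly bounded, since $l\gamma<kd$. Thus (4.3) holds on a fixed ball in $M$, with a fixed constant, for all bases near the given one. The orthonormal bases form a compact set, and finitely many such neighborhoods cover it.\hfill$\Box$

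\begin{thm} There are $\eta,C>0$ such that, for all $u\in\cE^1$,
\be \cF(u)\geq\eta\big(\sup u-\cE(u)\big)-C.\ee
\end{thm}
\noindent\textit{Proof}. By (P1) we may assume that $u\in\mathcal H$ and $\sup u=0$. Take $\gamma$ from Lemma 4.2 and $\alpha$ from (P2). Fix $\eta\in(0,1)$ small, and then $k$ large and divisible, such that
\be \frac2\gamma+\frac2k+\frac{4\eta}\alpha\leq1.\ee
Choose an orthonormal basis $s_i$ of $R_k$ which is also orthogonal for the $L^2$ product with weight $e^{-k(1-\eta)u}$. Put
$$e^{-\lambda_i}=\int_X|s_i|^2e^{-k(1-\eta)u}\omega_0^3,\qquad \psi=\frac1k\log\sum_ie^{\lambda_i}|s_i|^2,\qquad E_k=\frac1{kd}\sum_i\lambda_i.$$
We have three relations:
\be \cE(u)\leq E_k,\qquad \int_Xe^{k(\psi-(1-\eta)u)}\omega_0^3=d,\qquad \psi\geq E_k+\frac1{kd}\sum_i\log|s_i|^2.\ee
The first is K. Zhang's estimate \cite[Proposition 4.2]{Zh}. It holds for all $u\in\mathcal H$ with $\sup u=0$, once $k$ is large in terms of $\eta$ and $\omega_0$. The second follows from the definitions. The third follows from the inequality of arithmetic and geometric means.

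Consider the fibre integrals
$$I_1=\int_{X_z}e^{-\gamma\psi}d\nu_z^0,\quad I_2=\int_{X_z}e^{k(\psi-(1-\eta)u)}d\nu_z^0,\quad I_3=\int_{X_z}e^{-\alpha u}d\nu_z^0.$$
By (4.6) and Lemma 4.2, $I_1\leq Ce^{-\gamma E_k}$ on a set of measure at least $a$. By (4.6) and (P2), the integrals of $I_2$ and $I_3$ over $M$ are bounded independently of $u$. So Chebyshev's inequality gives a set $U\subset M$ with $\mu_0(U)\geq a/2$ on which
$$I_1\leq Ce^{-\gamma E_k},\qquad I_2\leq C,\qquad I_3\leq C.$$
Now write
$$-2u=-2(1-\eta)\psi+2(1-\eta)\big(\psi-(1-\eta)u\big)-2(2\eta-\eta^2)u.$$
Since $\nu_z^0$ is a probability measure, (4.5) allows us to apply H\"older's inequality. On $U$ it gives
$$e^{-b_u}\leq I_1^{\frac{2(1-\eta)}\gamma}\,I_2^{\frac{2(1-\eta)}k}\,I_3^{\frac{2(2\eta-\eta^2)}\alpha}\leq Ce^{-2(1-\eta)E_k}.$$
Integrating $e^{b_u}$ over $U$, we get
$$\cL(u)\geq(1-\eta)E_k-C\geq(1-\eta)\cE(u)-C,$$
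which is (4.4).\hfill$\Box$

\section{Existence}

\begin{lem} The functional $\cF$ attains its infimum on $\cE^1$.
\end{lem}
\noindent\textit{Proof}. Let $u_j$ be a minimizing sequence with $\sup u_j=0$. By Theorem 4.1, $\cE(u_j)$ is bounded below. By (P1) and (P2), a subsequence converges in $L^1$ and almost everywhere to some $u\in\cE^1$, and $\cE(u)\geq\limsup\cE(u_j)$.

The functions $e^{-2u_j}$ are bounded in $L^2$, so they converge to $e^{-2u}$ in $L^1$. By Fubini's theorem, along a further subsequence $b_{u_j}\to b_u$ almost everywhere on $M$. Since $b_{u_j}\leq0$, dominated convergence gives $\cL(u_j)\to\cL(u)$. Hence $u$ is a minimizer.\hfill$\Box$

\begin{lem} Let $u\in\cE^1$ be a minimizer of $\cF$, normalized by adding a constant so that $\Vol(e^uG_0)=\pi^2V/6$. Then $u\in\mathcal H$, and $u$ solves $(2.6)$. Moreover, $\|u\|_{C^3}$ is bounded in terms of $\|u\|_{L^\infty}$ and $G_0$.
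\end{lem}
\noindent\textit{Proof}. Let $f$ be continuous. Since $\cL$ is increasing,
$$\cL(u+tf)-\cE(P(u+tf))\geq\cF(P(u+tf))\geq\cF(u),$$
with equality at $t=0$. Where $b_u$ is finite, the $t$-derivative of $b_{u+tf}$ is twice an average of $f$, so it is uniformly bounded. We may thus differentiate under the integral. The normalization of $u$ gives
\be \frac d{dt}\Big|_{t=0}\cL(u+tf)=\frac1V\int_Xf\,e^{2b_u-2u}dm_0.\ee
By (P3), $u$ is a weak solution of (2.6).

The function $b_u$ is bounded above, and $e^{-2u}\in L^2$ by (P2). So $u$ is continuous by (P4), and $|b_u|\leq2\|u\|_{L^\infty}$.

Next we use the Laplacian estimate of \cite[Theorem B.1]{BBEGZ}. Suppose that a bounded $\omega_0$-psh function solves $\omega_u^3=e^{\psi^+-\psi^-}dm_0$, where $\psi^\pm$ are bounded and $dd^c\psi^\pm\geq-C\omega_0$. The estimate says that $\omega_u\leq C'\omega_0$, where $C'$ depends only on these bounds. We take $\psi^-=2u$ and $\psi^+=2b_u\circ p$. The latter is admissible by Lemma 4.1.

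It follows that $u$ is bounded in $C^{1,\theta}$ for all $\theta<1$. By (2.5), the same is true of $b_u$. Thus (2.6) has a positive H\"older continuous right hand side, and its solution has bounded Laplacian. By Y. Wang's theorem \cite{Wa}, such a solution is bounded in $C^{2,\theta'}$ for some $\theta'>0$. The equation gives $\omega_u\geq c\,\omega_0$ with $c>0$. Finally, $b_u$ is always as regular as $u$, so the Schauder estimates give bounds for all derivatives.\hfill$\Box$\\

Lemmas 5.1 and 5.2 give the existence theorem.

\begin{thm} If $\Omega$ is ample, then $M$ carries a complex Finsler metric with negative Kobayashi curvature and $\cD=1$.
\end{thm}

\section{Uniqueness}

We first show that solutions are isolated, and then join any two of them by a path of solutions.

\begin{lem} Every solution $u\in\mathcal H$ of $(2.6)$ is isolated in $C^{2,\theta}(X)$, for $0<\theta<1$.
\end{lem}
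\noindent\textit{Proof}. Let $\varphi,\nu_z,m$ belong to $G=e^uG_0$, so that $dm=\omega_u^3$. Norms are taken with respect to the K\"ahler metric $(\varphi_{a\bar b})$ of $X$. For a real function $f$ on $X$, put $\langle f\rangle(z)=\int_{X_z}f\,d\nu_z$.

The linearization of $u\mapsto\log(\omega_u^3/dm_0)+2u-2b_u$ is
\be f\longmapsto\varphi^{a\bar b}f_{a\bar b}+2f-4\langle f\rangle.\ee
As a map $C^{2,\theta}\to C^\theta$ it is a compact perturbation of the Laplacian, so it is Fredholm of index zero. By the inverse function theorem, it suffices to prove that it is injective.

Let $f$ lie in the kernel. It is smooth by elliptic regularity. Multiply (6.1) by $f$, integrate against $dm$, and split $\bar\partial f$ into its horizontal and vertical parts. Using (2.4), we obtain
\be \int_X|\bar\partial_Hf|^2dm+\int_X\Big(|\bar\partial_Vf|^2-2(f-\langle f\rangle)^2\Big)dm+2\int_X\langle f\rangle^2dm=0.\ee

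On a fibre, $d\nu_z$ is a constant multiple of $e^{-2\varphi}d\lambda(w)$. Let $\square=\bar\partial^*\bar\partial$ be the corresponding weighted Laplacian of the fibre, and let $Y_h$ be the $(1,0)$-gradient of a function $h$ on it. The Bochner formula reads
$$\int_{X_z}|\square h|^2d\nu_z=\int_{X_z}|\bar\partial Y_h|^2d\nu_z+2\int_{X_z}|\bar\partial h|^2d\nu_z$$
(cf. \cite[\S2.4]{Fu}). So the nonzero eigenvalues of $\square$ are at least $2$, and eigenfunctions with eigenvalue $2$ have holomorphic gradient. The middle term of (6.2) is therefore nonnegative, and all three terms vanish.

Let $Y$ be the $(1,0)$-gradient of $f$ on $X$. It is vertical, because $\bar\partial_Hf=0$. It is holomorphic along the fibres, because the middle term vanishes. Since the vertical bundle is a holomorphic subbundle, $\bar\partial Y$ takes vertical values. For a horizontal vector $U$ and a vertical vector $W$, the symmetry of the Hessian gives
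$$(\bar\partial_{\bar U}Y,W)=\nabla^2f(\bar U,\bar W)=(\bar\partial_{\bar W}Y,U)=0,$$
where $(\cdot,\cdot)$ is the Hermitian product. Hence $\bar\partial_{\bar U}Y=0$, and $Y$ is holomorphic on $X$. By Lemma 3.2, $Y=0$. So $f$ is constant, and $\langle f\rangle=0$ gives $f=0$.\hfill$\Box$

\begin{thm} Equation $(2.6)$ has exactly one solution in $\mathcal H$, and this solution minimizes $\cF$ on $\cE^1$.
\end{thm}
\noindent\textit{Proof}. Let $u_0\in\mathcal H$ be a solution, let $u_1$ be a bounded $\omega_0$-psh function, and let $u_t$ be the geodesic joining them. As $t$ decreases to $0$, the quotients $(u_t-u_0)/t$ decrease to a bounded function $\dot u_0$. By Lemma 4.1, the computation (5.1), and (2.6),
$$\cL(u_1)-\cL(u_0)\geq\frac d{dt}\Big|_{t=0^+}\cL(u_t)=\frac1V\int_X\dot u_0\,\omega_{u_0}^3.$$
By (P5) and (P1),
$$\cE(u_1)-\cE(u_0)=\lim_{t\to0^+}\frac{\cE(u_t)-\cE(u_0)}t\leq\frac1V\int_X\dot u_0\,\omega_{u_0}^3.$$
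Thus $\cF(u_1)\geq\cF(u_0)$. By decreasing approximation, $u_0$ minimizes $\cF$ on $\cE^1$.

Now suppose that $u_1\in\mathcal H$ is a second solution. Both solutions are minimizers, and both have volume $\pi^2V/6$ by Lemma 2.1. Hence $\cE(u_0)=\cE(u_1)$, and $\cE(u_t)$ is constant. Since $\cF(u_t)$ is convex, every $u_t$ is a minimizer. It follows that $\cL(u_t)$ is constant too.

By Lemma 5.2, the functions $u_t$ are smooth solutions of (2.6), uniformly bounded in $C^3$. The path $t\mapsto u_t$ is continuous in $C^0$, and so in $C^{2,\theta}$. By Lemma 6.1 it is constant. Therefore $u_0=u_1$.\hfill$\Box$\\

\noindent\textit{Proof of Theorem 1.1}. Clearly $(ii)$ implies $(i)$. Suppose $\cD>0$. Then the $2\times2$ Hermitian matrix $(K_{i\bar j})$ is definite, and its sign is constant since $X$ is connected. If it is negative, $\omega$ is a K\"ahler form and $\Omega$ is ample. If it is positive, $M=\mathbb{CP}^2$ by a theorem of Feng, Liu and Wan \cite{FLW2}. So $(i)$ implies $(iii)$.

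On $\mathbb{CP}^2$, a multiple of the Fubini-Study metric has $\cD=1$. If $\Omega$ is ample, we use Theorem 5.1. So $(iii)$ implies $(ii)$.

Finally, let $\Omega$ be ample. Then $M\neq\mathbb{CP}^2$, so any metric with $\cD=1$ has negative Kobayashi curvature. It is unique by Theorem 6.1, and its volume is given by Lemma 2.1.\hfill$\Box$\\

Taking $G_0=G_M$ in Theorem 6.1 gives the following inequality. Its equality case follows from Lemma 5.2 and uniqueness.

\begin{thm} Let $G=e^uG_M$ be a complex Finsler metric of negative Kobayashi curvature, and let $\cE(u)$ be computed with respect to $G_M$. Then
$$\Vol(G)\geq\frac{\pi^2}6(c_1^2-c_2)\,e^{2\cE(u)},$$
with equality if and only if $G$ is a constant multiple of $G_M$.
\end{thm}

\section{The Hermitian case}

In this section we prove Theorem 1.2. If $M$ is a ball quotient, a multiple of the complex hyperbolic metric has $\cD=1$. By uniqueness it equals $G_M$, which is then Hermitian and K\"ahler. If $G_M$ is a K\"ahler Finsler metric, it is Hermitian by \cite[Theorems 1.1 and 1.5]{LQ}, because its Kobayashi curvature is negative. It remains to prove the following statement.

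\begin{thm} If a compact complex surface has a Hermitian metric $g$ with negative Kobayashi curvature and $\cD=1$, then it is a ball quotient.
\end{thm}
\noindent\textit{Proof}. Choose a local unitary frame, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Write the Chern curvature $R$ of $g$ as
$$-\sqrt{-1}R=\chi\otimes\mathrm{Id}+\sum_aF^a\otimes\sigma_a,$$
with real $(1,1)$-forms $\chi$ and $F^a$. For a unit vector $v$, put $x_a=g(\sigma_av,v)$. As $v$ varies, $x$ covers the unit sphere of $\mathbb R^3$, and
\be -\sqrt{-1}K_{i\bar j}(v)\,dz^i\wedge d\bar z^j=\chi+\sum_ax_aF^a.\ee
The form $\chi$ is closed, being a multiple of the Chern-Ricci form. It is positive, being the average of (7.1). So $\chi$ is a K\"ahler form.

Since $\beta=\det g$, the equation $\cD=1$ implies that the square of (7.1) does not depend on $x$. Separating the odd and even parts in $x$ gives
\be \chi\wedge F^a=0,\qquad F^a\wedge F^b=-h\,\delta^{ab}\chi^2\ee
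for a function $h$ on $M$. The first equation says that the forms $F^a$ are anti-self-dual for $\chi$. Hence $h\geq0$, and the zeros of $h$ are the points where all $F^a$ vanish.

Let $E$ be the real bundle of traceless self-adjoint endomorphisms of $(T'M,g)$, with its induced connection $\nabla$. Then $F=\sum F^a\otimes\sigma_a$ is an $E$-valued $2$-form. It satisfies $d_\nabla F=0$ by the Bianchi identity, and $d_\nabla^*F=0$ by anti-self-duality. If $F$ vanished on an open set, it would vanish identically by unique continuation. Then $T'M$ would be projectively flat, and $c_1^2=4c_2$. This contradicts $0<c_1^2\leq3c_2$, which holds because $K_M$ is ample \cite{Ya}. So $U=\{h>0\}$ is dense.

On $U$ we use the classical argument of Pleba\'nski and Capovilla-Dell-Jacobson (see \cite{Fi}). For the metric $\sqrt h\,\chi$, the forms $F^a$ are orthogonal and have the same constant length. Thus, up to a constant factor, $F$ identifies $E$ isometrically with the bundle $\Lambda^-$ of anti-self-dual forms. Under this identification $\nabla$ is a metric connection on $\Lambda^-$, and $d_\nabla F=0$ says that it is torsion free. It is therefore the Levi-Civita connection of $\Lambda^-$.

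The curvature of $\nabla$ is a constant multiple of $F$, so it acts on $\Lambda^-$ as a multiple of the identity. The traceless part of this action is the anti-self-dual Weyl curvature $W^-$. Hence $W^-=0$ on $U$. By conformal invariance and density, the K\"ahler metric $\chi$ has $W^-=0$ on all of $M$.

A compact K\"ahler surface with $W^-=0$ is locally symmetric. It either has constant holomorphic curvature, or is locally a product of two curves with opposite constant curvatures \cite{Der,Br}. Since $K_M$ is ample, the only possibility is constant negative holomorphic curvature. Thus $M$ is a quotient of the ball.\hfill$\Box$

\end{document}
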